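\documentclass{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\operatorname{Lip}_c}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathcal E}

\begin{document}

\title{A Lorentz-invariant Michael--Simon inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46E35, 53C42, 53C50}
\keywords{Michael--Simon inequality, spacelike submanifolds, Minkowski space, mean curvature, Hardy inequality}

\begin{abstract}
A Sobolev inequality of Michael--Simon type is proved on arbitrary $n$-dimensional spacelike submanifolds of the pseudo-Euclidean space $\R^{n,m}$, and in particular on spacelike hypersurfaces of Minkowski space. The only curvature involved is the mean curvature, and the constant depends neither on the submanifold nor on its codimension. The bound on the slope required in earlier inequalities is thus removed. The result covers every exponent $p\geq 2$, with conclusions of Trudinger and Morrey type when $p\geq n$. In contrast with the Euclidean case, the inequality is shown to fail for $p\leq 2-\frac1n$. The proof rests on a Hardy-type inequality which controls the whole second fundamental form by the mean curvature.
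\end{abstract}

\maketitle

\section{Introduction}

The inequality of Michael and Simon \cite{MS} and Allard \cite{Al} is a basic tool for analysis on submanifolds. If $M$ is an $n$-dimensional submanifold of a Euclidean space, with mean curvature vector $H$, and $1\leq p<n$, then
\begin{equation}\label{MS}
\|u\|_{L^{\frac{np}{n-p}}(M)}\leq c\,\big(\|\nabla u\|_{L^p(M)}+\|Hu\|_{L^p(M)}\big)
\end{equation}
for every compactly supported Lipschitz function $u$ on $M$. Its strength is that $c$ depends only on $n$ and $p$, so that it can be applied before anything is known about the regularity of $M$.

Let now the ambient space be $\R^{n,m}$, that is, $\R^{n+m}$ with a quadratic form of signature $(n,m)$. An $n$-dimensional submanifold is called spacelike if the metric induced on it is Riemannian, and maximal if, moreover, $H=0$. When $m=1$, these are the hypersurfaces of Minkowski space studied in \cite{Ca, CY, BS}, which occur in general relativity and in Born--Infeld electrostatics \cite{BIMM}. Higher codimensions arise in connection with the Monge--Amp\`ere equation \cite{JX, Wa} and with $G_2$-geometry \cite{Do, Li}.

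The counterparts of \eqref{MS} available in this setting involve the slope of $M$, a quantity which measures how close its tangent spaces come to the light cone. For the graph of a real-valued function $g$, it amounts to the supremum of $(1-|Dg|^2)^{-1/2}$. By adapting the method of Brendle \cite{Br}, Tsai and Wang \cite{TsW} proved an isoperimetric-type inequality for spacelike submanifolds, with a constant depending on the slope. They also pointed out the difficulty of obtaining a constant that depends on the dimensions alone. Sobolev inequalities in Minkowski space, again in terms of the slope, were subsequently derived by Xu \cite{Xu}. This dependence has two disadvantages. The slope is not Lorentz invariant, although each norm in \eqref{MS} is. Moreover, bounding the slope is the central difficulty in the theory of prescribed mean curvature equations \cite{BS, Li, BIMM}, so that it can hardly be taken as a hypothesis. The problem is then whether \eqref{MS} holds on all spacelike submanifolds with a universal constant. To our knowledge, no such inequality was available, even for maximal hypersurfaces.

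We show that it does hold if $2\leq p<n$, with $c=c(n,p)$. In particular,
$$
\bigg(\int_M|u|^{\frac{2n}{n-2}}\,dV\bigg)^{\frac{n-2}{n}}\leq c(n)\int_M\big(|\nabla u|^2+|H|^2u^2\big)\,dV
$$
for every spacelike immersion of an $n$-manifold $M$ into $\R^{n,m}$, with $n\geq3$ and $m\geq 1$. No completeness or acausality is assumed, $M$ need not be a graph, and $H$ need not be small. The inequality is an instance of a comparison principle, valid for every $n\geq2$, which transfers to $M$ the Euclidean Sobolev inequalities for convex integrands of at least quadratic growth. Inequalities of Trudinger and Morrey type and Orlicz--Sobolev inequalities follow as well. A further consequence is a Euclidean lower bound for the volume of geodesic balls on which $H$ has small $L^n$-norm.

A restriction on the exponent is unavoidable. We prove that no universal constant exists in \eqref{MS} if $p\leq 2-\frac1n$, already for hypersurfaces. Hence $2$ is the least exponent that is admissible in all dimensions $n\geq 3$. For a fixed $n$, the range $2-\frac1n<p<2$ is not decided here.

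The Euclidean proofs of \eqref{MS} go through the case $p=1$, and therefore cannot be reproduced. Our argument has three steps. The main one is the Hardy-type inequality
\begin{equation}\label{introhardy}
\int_M|A|^2u^2\,dV\leq c(n)\int_M\big(|\nabla u|^2+|H|^2u^2\big)\,dV
\end{equation}
for the second fundamental form $A$. It is obtained from a vector field, built from a flag of null subspaces of $\R^{n,m}$, whose length is controlled by $|A|$ and whose divergence dominates $|A|^2$ up to terms containing $H$. Computations of this kind have a long history. Subharmonic functions of the tangent plane of a maximal submanifold are exploited in \cite{JX, Th, Li}, and Busemann functions of the Gauss map of a hypersurface are used in \cite{CSZ}. Integral estimates for the second fundamental form of graphs, with weights depending on the slope, are proved in \cite{BIMM}. The use of a complete null flag is what makes \eqref{introhardy} free of weights and valid in any codimension.

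In the second step, a function on $M$ is split into pieces on each of which the metric is comparable to a constant one. This yields an $L^1$-Sobolev inequality with $A$ in the place of $H$ and, together with \eqref{introhardy}, a Faber--Krahn inequality. The last step turns this weak estimate into strong ones through Maz'ya's truncation method \cite{Ma}; see \cite{BCLS, CD} for the use of that method in other situations where symmetrization is unavailable.

\section{Spacelike submanifolds and null coordinates}\label{sec:background}

Throughout, $n\geq2$, $m\geq1$, $n'=\frac n{n-1}$, and $\omega_n$ is the volume of the unit ball in $\R^n$. The space $\R^{n,m}$ is $\R^{n+m}$ with the bilinear form
$$
\langle \xi,\eta\rangle=\sum_{i=1}^n\xi_i\eta_i-\sum_{i=n+1}^{n+m}\xi_i\eta_i .
$$
By a \emph{spacelike submanifold} of $\R^{n,m}$ we mean a connected $n$-dimensional manifold $M$ without boundary, not necessarily complete, with a smooth immersion $X:M\to\R^{n,m}$ that induces a Riemannian metric. The symbols $\nabla$, $\nabla^2$, $\Delta$, $\Ric$ and $dV$ refer to this metric, whereas $D$ stands for Euclidean differentiation. The volume of a set $E$ is denoted by $|E|$, and the space of compactly supported Lipschitz functions on $M$ by $\Lip(M)$.

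At each point of $M$, a vector $\xi\in\R^{n,m}$ splits into a tangential part $\xi^\top$ and a normal part $\xi^\perp$. The form $-\langle\cdot,\cdot\rangle$ is positive definite on the normal spaces, and lengths and orthonormality of normal vectors refer to it. We denote by $A$ the vector-valued second fundamental form, by $|A|$ its Hilbert--Schmidt norm, and by $H=\tr A=\Delta X$ the mean curvature vector. Thus
\begin{equation}\label{HA}
|H|\leq\sqrt n\,|A|.
\end{equation}
If $e_1,\dots,e_n$ is an orthonormal basis of a tangent space, the Gauss equation gives
\begin{equation}\label{gauss}
\Ric(e_i,e_i)=\langle A(e_i,e_i),H\rangle+\sum_{j=1}^n|A(e_i,e_j)|^2 .
\end{equation}
For $\ell\in\R^{n,m}$, the function $U_\ell=\langle X,\ell\rangle$ satisfies
\begin{equation}\label{hess}
\nabla U_\ell=\ell^\top,\qquad \nabla^2U_\ell=\langle A,\ell^\perp\rangle .
\end{equation}

When $m=1$ and $M$ is the graph of a function $g$ of the variable $y\in\R^n$, with $|Dg|<1$, one has
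\begin{equation}\label{graph}
dV=\sqrt{1-|Dg|^2}\,dy,\qquad |\nabla u|^2=|Du|^2+\frac{(Du\cdot Dg)^2}{1-|Dg|^2},\qquad |H|=|\mathcal M(g)|,
\end{equation}
where $\mathcal M(g)$ is the Euclidean divergence of $Dg/\sqrt{1-|Dg|^2}$.

The inclusion $\R^{n,m}\subset\R^{n,m+1}$ changes neither the metric of $M$ nor $|A|$ and $|H|$. In proving inequalities with constants independent of $m$, we may therefore assume that $m\geq n$. In this case, let $\epsilon_1,\dots,\epsilon_{n+m}$ be the standard basis, and set
$$
\ell_i=\epsilon_i+\epsilon_{n+i},\qquad U_i=U_{\ell_i},\qquad L_k=\operatorname{span}\{\ell_1,\dots,\ell_k\}
$$
for $i,k=1,\dots,n$. The form $\langle\cdot,\cdot\rangle$ vanishes identically on $L_n$. We refer to $U=(U_1,\dots,U_n)$ as null coordinates on $M$.

\begin{lemma}\label{null}
Let $M$ be a spacelike submanifold of $\R^{n,m}$, with $m\geq n$.

{\rm (i)} If $\ell\in L_n\setminus\{0\}$, then $\nabla U_\ell$ vanishes nowhere, and
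\begin{equation}\label{loggrad}
\big|\nabla\log|\nabla U_\ell|\big|\leq|A|.
\end{equation}
In particular, $U:M\to\R^n$ is a local diffeomorphism.

{\rm (ii)} For every $x\in M$, there exist vectors $\lambda_1,\dots,\lambda_n$ such that $\lambda_1,\dots,\lambda_k$ is a basis of $L_k$ for each $k$, and the systems $\lambda_1^\top,\dots,\lambda_n^\top$ and $\lambda_1^\perp,\dots,\lambda_n^\perp$ are both orthonormal at $x$.
\end{lemma}

\begin{proof}
If $\ell,\ell'\in L_n$, then $\langle\ell,\ell'\rangle=0$, that is,
\begin{equation}\label{iso}
\langle\ell^\top,\ell'^\top\rangle=-\langle\ell^\perp,\ell'^\perp\rangle .
\end{equation}
Hence $|\ell^\top|=|\ell^\perp|$, and $\ell^\top=0$ only if $\ell=0$. By \eqref{hess},
$$
\big|\nabla|\nabla U_\ell|\big|\leq|\nabla^2U_\ell|\leq|A||\ell^\perp|=|A||\nabla U_\ell| .
$$
This proves (i). To obtain (ii), apply the Gram--Schmidt process to $\ell_1,\dots,\ell_n$ with respect to the scalar product on $L_n$ defined by either side of \eqref{iso} at $x$.
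\end{proof}

\section{Main results}\label{sec:main}

Given a spacelike submanifold $M$ and a function $u\in\Lip(M)$, we set
$$
\E_p(u)=\|\nabla u\|_{L^p(M)}+\|Hu\|_{L^p(M)},\qquad V(u)=|\{u\neq0\}| .
$$

\subsection{The inequalities}

The following theorem is the spacelike version of \eqref{MS}, together with its borderline and supercritical forms.

\begin{theorem}\label{thm:main}{\rm\bf [Michael--Simon inequality on spacelike submanifolds]}
Let $n\geq2$ and $2\leq p<\infty$. There exists a constant $c=c(n,p)$ such that the following holds for every $m\geq1$, every spacelike submanifold $M$ of $\R^{n,m}$, and every $u\in\Lip(M)\setminus\{0\}$.

{\rm (i)} If $p<n$, then
\begin{equation}\label{main1}
\|u\|_{L^{\frac{np}{n-p}}(M)}\leq c\,\E_p(u).
\end{equation}

{\rm (ii)} If $p=n$, then
\begin{equation}\label{main2}
\int_M\bigg[\exp\bigg(\Big(\frac{|u|}{c\,\E_n(u)}\Big)^{n'}\bigg)-1\bigg]\,dV\leq V(u).
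\end{equation}

{\rm (iii)} If $p>n$, then
\begin{equation}\label{main3}
\|u\|_{L^\infty(M)}\leq c\,V(u)^{\frac1n-\frac1p}\,\E_p(u).
\end{equation}
\end{theorem}

All three inequalities are derived from a principle of P\'olya--Szeg\H{o} type.

\begin{theorem}\label{thm:comp}{\rm\bf [Comparison with Euclidean space]}
There exists a constant $c=c(n)>0$ with the following property. Let $M$ be a spacelike submanifold of $\R^{n,m}$ and let $u\in\Lip(M)$. Then there exists a nonnegative radial Lipschitz function $v$ on $\R^n$, vanishing outside a ball of volume $2V(u)$, such that
\begin{equation}\label{comp1}
|\{|u|>t\}|\leq|\{v>t\}|\qquad\text{for $t\geq0$,}
\end{equation}
and
\begin{equation}\label{comp2}
\int_{\R^n}\Phi(c|Dv|)\,dy\leq\frac12\int_M\big(\Phi(|\nabla u|)+\Phi(|H||u|)\big)\,dV
\end{equation}
for every function $\Phi:[0,\infty)\to[0,\infty)$ such that $\Phi(0)=0$ and $t\mapsto\Phi(\sqrt t)$ is convex.
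\end{theorem}

In the next statement, $B(x,R)$ denotes a geodesic ball in $M$. The assumption on $H$ is invariant under scaling.

\begin{corollary}\label{cor:vol}{\rm\bf [Noncollapsing]}
There exists $\varepsilon=\varepsilon(n)>0$ such that the following holds on every spacelike submanifold $M$ of $\R^{n,m}$. If $B(x,R)$ has compact closure in $M$ and $\|H\|_{L^n(B(x,R))}\leq\varepsilon$, then
$$
|B(x,R)|\geq(\varepsilon R)^n .
$$
In particular, if $M$ is complete and $H\in L^n(M)$, then $|B(x,R)|\geq(\varepsilon R/4)^n$ for each $x\in M$ and all sufficiently large $R$.
\end{corollary}

\subsection{The role of the assumptions}

The mean curvature cannot be omitted from \eqref{main1}, and the full Euclidean range of exponents is not admissible.

\begin{proposition}\label{nec}{\rm\bf [Counterexamples]}
Let $1\leq p<n$.

{\rm (i)} There is no constant $c$ such that
\begin{equation}\label{noH}
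\|u\|_{L^{\frac{np}{n-p}}(M)}\leq c\,\|\nabla u\|_{L^p(M)}
\end{equation}
for every spacelike submanifold $M$ of $\R^{n,1}$ and every $u\in\Lip(M)$.

{\rm (ii)} If $p\leq2-\frac1n$, there is no constant $c$ such that \eqref{main1} holds for every spacelike submanifold $M$ of $\R^{n,1}$ and every $u\in\Lip(M)$.

{\rm (iii)} If $p\leq\frac32$, there is a single maximal hypersurface of $\R^{n,1}$ on which \eqref{main1} fails for every constant $c$.
\end{proposition}

By the coarea formula, the case $p=1$ of part (iii) rules out an isoperimetric inequality with a dimensional constant on maximal hypersurfaces. Theorem \ref{thm:main} is thus not a consequence of an inequality of that kind.

\begin{remark}\label{rem:indef}
It is also relevant that the normal spaces be negative definite. Endow $\mathbb C^{N+1}$ with the quadratic form $\sum_{k=0}^N(-1)^k|w_k|^2$, and immerse the unit disk by
$$
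w_k=\binom Nk^{\frac12}\frac{z^{k+1}}{k+1},\qquad k=0,\dots,N.
$$
The induced metric is $(1-|z|^2)^N|dz|^2$, and $H=0$, since the immersion is conformal and harmonic. The disk $\{|z|\leq N^{-1/2}\}$ carries at least one half of the total area, while its conformal capacity in the unit disk tends to $0$ as $N\to\infty$. Hence \eqref{main2} cannot hold for these surfaces with a constant independent of $N$.
\end{remark}

We close this section with three applications of Theorems \ref{thm:main} and \ref{thm:comp}.

\begin{example}{\bf [Orlicz--Sobolev inequalities]}
Let $\Phi$ be as in Theorem \ref{thm:comp}, and assume that
$$
K(t)=\bigg(\int_0^t\Big(\frac s{\Phi(s)}\Big)^{\frac1{n-1}}\,ds\bigg)^{\frac1{n'}}
$$
is finite for $t>0$. Let $\Phi_n=\Phi\circ K^{-1}$, with $\Phi_n=\infty$ beyond the range of $K$. A theorem of Cianchi \cite{Ci} states that $\|v\|_{L^{\Phi_n}(\R^n)}\leq c(n)\|Dv\|_{L^\Phi(\R^n)}$ for $v\in\Lip(\R^n)$, the norms being Luxemburg norms. Applying Theorem \ref{thm:comp} to $u$ divided by $\|\nabla u\|_{L^\Phi(M)}+\|Hu\|_{L^\Phi(M)}$, we obtain
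$$
\|u\|_{L^{\Phi_n}(M)}\leq c(n)\big(\|\nabla u\|_{L^\Phi(M)}+\|Hu\|_{L^\Phi(M)}\big)\qquad\text{for $u\in\Lip(M)$.}
$$
\end{example}

\begin{example}{\bf [Pseudo-hyperbolic spaces]}
Let $M$ be an $n$-dimensional spacelike submanifold of $\mathbb H^{n,m}=\{\xi\in\R^{n,m+1}:\langle\xi,\xi\rangle=-1\}$, which is anti-de Sitter space when $m=1$. If $H_0$ is its mean curvature vector in $\mathbb H^{n,m}$, then $|H|^2=|H_0|^2+n^2$. Therefore, if $n\geq3$,
$$
\|u\|^2_{L^{\frac{2n}{n-2}}(M)}\leq c(n)\int_M\big(|\nabla u|^2+(1+|H_0|^2)u^2\big)\,dV\qquad\text{for $u\in\Lip(M)$.}
$$
\end{example}

\begin{example}{\bf [Monge--Amp\`ere metrics]}
Let $\Omega$ be any domain in $\R^n$, $n\geq3$, and let $\varphi\in C^\infty(\Omega)$ satisfy $D^2\varphi>0$ and $\det D^2\varphi=1$. Endow $\R^n\times\R^n$ with the quadratic form $(y,z)\mapsto y\cdot z$, of signature $(n,n)$. The immersion $X(y)=(y,D\varphi(y))$ induces the metric $D^2\varphi$, with $dV=dy$. It is maximal, because the matrix $(D^2\varphi)^{-1}$ is divergence free; see also \cite{Wa}. Hence
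$$
\|u\|^2_{L^{\frac{2n}{n-2}}(\Omega)}\leq c(n)\int_\Omega(D^2\varphi)^{-1}Du\cdot Du\,dy\qquad\text{for $u\in\Lip(\Omega)$.}
$$
On convex domains, such an inequality is due to Tian and Wang \cite{TiW}, who also allow for non-constant determinants. Here $\Omega$ is arbitrary and $\varphi$ is only locally convex.
\end{example}

\section{A Hardy-type inequality for the second fundamental form}\label{sec:hardy}

In this section we prove \eqref{introhardy}, in the following explicit form.

\begin{theorem}\label{thm:hardy}{\rm\bf [Hardy-type inequality]}
Let $M$ be a spacelike submanifold of $\R^{n,m}$. Then
\begin{equation}\label{hardy}
\|Au\|_{L^2(M)}\leq5n^{\frac32}(n+1)\,\E_2(u)
\end{equation}
for every $u\in\Lip(M)$.
\end{theorem}

We assume that $m\geq n$ and use the null coordinates of Section \ref{sec:background}. Given smooth functions $f$ and $f'$ on $M$, consider the vector field
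$$
T(f,f')=\nabla_{\nabla f'}\nabla f-(\Delta f)\nabla f'.
$$
Since $\dv\nabla^2f-\nabla\Delta f=\Ric(\nabla f,\cdot)$, no third derivatives appear in its divergence:
\begin{equation}\label{bochner}
\dv T(f,f')=\Ric(\nabla f,\nabla f')+\langle\nabla^2f,\nabla^2f'\rangle-\Delta f\,\Delta f'.
\end{equation}
For $k=1,\dots,n$, let $G_k$ be the Gram matrix of $\nabla U_1,\dots,\nabla U_k$. It is invertible by Lemma \ref{null}, and we denote the entries of its inverse by $G_k^{ab}$. Define the smooth vector fields
\begin{equation}\label{Y}
Y_k=\sum_{a,b=1}^kG_k^{ab}\,T(U_a,U_b),\qquad Y=\sum_{k=1}^nY_k .
\end{equation}
If $H=0$, then $Y_k$ is the gradient of $\frac12\log\det G_k$.

\begin{lemma}\label{lem:Y}
The vector field $Y$ satisfies
\begin{equation}\label{Y1}
|Y|\leq2n^{\frac32}|A|
\end{equation}
and
\begin{equation}\label{Y2}
\dv Y\geq\frac{|A|^2}{n+1}-5n^{\frac32}|A||H|.
\end{equation}
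\end{lemma}

\begin{proof}
Under a constant change of basis of $L_k$, the matrices $G_k$ and $(T(U_a,U_b))_{a,b\leq k}$ undergo the same congruence. Hence $Y_k$ does not depend on the basis of $L_k$ used to define it.

Fix $x\in M$, and replace $\ell_1,\dots,\ell_n$ with the constant vectors $\lambda_1,\dots,\lambda_n$ provided by Lemma \ref{null} (ii). At the point $x$, set $e_i=\lambda_i^\top$ and $\nu_i=\lambda_i^\perp$, and complete $\nu_1,\dots,\nu_n$ to an orthonormal basis $\nu_1,\dots,\nu_m$ of the normal space. Let
$$
h^\alpha_{ij}=\langle A(e_i,e_j),\nu_\alpha\rangle,\qquad H^\alpha=\sum_jh^\alpha_{jj}.
$$
Here and below, $i$ and $j$ range from $1$ to $n$, and $\alpha$ from $1$ to $m$. By \eqref{hess} and \eqref{gauss}, the following identities hold at $x$ for $a,b\leq k$:
\begin{gather*}
\nabla U_a=e_a,\qquad\nabla^2U_a(e_i,e_j)=h^a_{ij},\qquad T(U_a,U_b)=\sum_j\big(h^a_{bj}-H^a\delta_{bj}\big)e_j,\\
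G_k^{ab}=\delta_{ab},\qquad e_j\big(G_k^{ab}\big)=-\big(h^a_{bj}+h^b_{aj}\big),\qquad
\Ric(e_a,e_a)=\sum_{\alpha,j}(h^\alpha_{aj})^2-\sum_\alpha h^\alpha_{aa}H^\alpha .
\end{gather*}
In particular,
$$
|Y_k|=\Big|\sum_{a\leq k}\sum_jh^a_{aj}e_j-\sum_{a\leq k}H^ae_a\Big|\leq\sqrt n\,|A|+|H|,
$$
and \eqref{Y1} follows from \eqref{HA}.

Next, equation \eqref{bochner} yields
\begin{align*}
\dv Y_k&=\sum_{a\leq k}\Big(\Ric(e_a,e_a)+\sum_{i,j}(h^a_{ij})^2-(H^a)^2\Big)\\
&\quad-\sum_{a,b\leq k}\sum_j\big(h^a_{bj}+h^b_{aj}\big)\big(h^a_{bj}-H^a\delta_{bj}\big)=Q_k+R_k,
\end{align*}
where
\begin{align*}
Q_k&=\sum_j\bigg(\sum_{a\leq k}\sum_\alpha(h^\alpha_{aj})^2+\sum_{a\leq k}\sum_i(h^a_{ij})^2-\sum_{a,b\leq k}\big(h^a_{bj}+h^b_{aj}\big)h^a_{bj}\bigg),\\
R_k&=-\sum_{a\leq k}\sum_\alpha h^\alpha_{aa}H^\alpha-\sum_{a\leq k}(H^a)^2+\sum_{a,b\leq k}h^a_{bb}H^a+\sum_{a,b\leq k}h^b_{ab}H^a .
\end{align*}
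By the Cauchy--Schwarz inequality and \eqref{HA}, each of the four sums in $R_k$ is bounded in absolute value by $\sqrt n\,|A||H|$. Thus
\begin{equation}\label{R}
\sum_{k=1}^n|R_k|\leq4n^{\frac32}|A||H| .
\end{equation}
Separating the terms with $\alpha\leq k$ and with $i\leq k$ in the first two sums of $Q_k$, we find that
\begin{equation}\label{Q}
Q_k=\sum_j\bigg(\sum_{a\leq k<\alpha}(h^\alpha_{aj})^2+\sum_{a\leq k<i}(h^a_{ij})^2+\frac12\sum_{a,b\leq k}\big(h^a_{bj}-h^b_{aj}\big)^2\bigg).
\end{equation}
If $\alpha>i$, the square $(h^\alpha_{ij})^2$ occurs in the first sum in \eqref{Q} for $k=i$. If $\alpha<i$, it occurs in the second sum for $k=\alpha$. Consequently,
\begin{equation}\label{S}
\sum_{k=1}^nQ_k\geq S,\qquad\text{where}\qquad S=\sum_{i,j}\sum_{\alpha\neq i}(h^\alpha_{ij})^2 .
\end{equation}

The components of $A$ missing from $S$ are those of the form $h^i_{ij}$. They are recovered from the symmetry and the trace of $A$. Indeed, $h^i_{ij}=h^i_{ji}$, and
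$$
(h^i_{ii})^2=\Big(H^i-\sum_{j\neq i}h^i_{jj}\Big)^2\leq n(H^i)^2+n\sum_{j\neq i}(h^i_{jj})^2 .
$$
For $j\neq i$, the squares $(h^i_{ji})^2$ and $(h^i_{jj})^2$ are distinct terms of $S$. Hence
\begin{equation}\label{AS}
|A|^2=S+\sum_i\sum_{j\neq i}(h^i_{ji})^2+\sum_i(h^i_{ii})^2\leq(n+1)S+n|H|^2 .
\end{equation}
From \eqref{R}, \eqref{S} and \eqref{AS} we infer that
$$
\dv Y\geq\frac{|A|^2}{n+1}-|H|^2-4n^{\frac32}|A||H|
$$
at $x$. Another use of \eqref{HA} gives \eqref{Y2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hardy}]
Multiply \eqref{Y2} by $u^2$ and integrate by parts. In view of \eqref{Y1},
\begin{align*}
\frac1{n+1}\int_M|A|^2u^2\,dV&\leq-2\int_Mu\,\langle\nabla u,Y\rangle\,dV+5n^{\frac32}\int_M|A||H|u^2\,dV\\
&\leq5n^{\frac32}\int_M|A||u|\big(|\nabla u|+|H||u|\big)\,dV\leq5n^{\frac32}\|Au\|_{L^2(M)}\,\E_2(u).
\end{align*}
Since $\|Au\|_{L^2(M)}$ is finite, \eqref{hardy} follows.
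\end{proof}

\section{Proof of the Sobolev inequalities}\label{sec:proof}

We first show that the case $p=1$ of \eqref{MS} becomes true if $H$ is replaced with $A$.

\begin{lemma}\label{lem:L1}
There exists a constant $c=c(n)$ such that
\begin{equation}\label{L1}
\|u\|_{L^{n'}(M)}\leq c\int_M\big(|\nabla u|+|A||u|\big)\,dV
\end{equation}
for every spacelike submanifold $M$ of $\R^{n,m}$ and every $u\in\Lip(M)$.
\end{lemma}

\begin{proof}
We may assume that $m\geq n$ and $u\geq0$. Let $\mathcal N$ be the set of all norms on $\R^n$ that derive from a scalar product, with the distance
$$
d(N,N')=\max_{\xi\neq0}\Big|\log\frac{N(\xi)}{N'(\xi)}\Big| .
$$
The group $GL_n(\R)$ acts transitively on $\mathcal N$ by isometries, and closed balls in $\mathcal N$ are compact. Let $\{N_i\}$ be a maximal subset of $\mathcal N$ whose points have mutual distance at least $1$. Every point of $\mathcal N$ is at distance less than $1$ from some $N_i$. By homogeneity and compactness, there is a number $\kappa=\kappa(n)$ such that no ball of radius $2$ contains more than $\kappa$ of the points $N_i$.

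By Lemma \ref{null} (i), the formula
$$
\gamma(x)(\xi)=|\nabla(\xi\cdot U)(x)|\qquad\text{for $x\in M$ and $\xi\in\R^n$}
$$
defines a map $\gamma:M\to\mathcal N$. Owing to \eqref{loggrad}, $d(\gamma(x),\gamma(x'))$ does not exceed the integral of $|A|$ along any curve joining $x$ to $x'$. Therefore the functions
$$
\chi_i=\min\big\{1,\big(2-d(\gamma,N_i)\big)_+\big\}
$$
are locally Lipschitz, and $|\nabla\chi_i|\leq|A|$ a.e. Moreover, $\nabla\chi_i=0$ a.e. in $\{\chi_i=0\}$. It follows that
\begin{equation}\label{chi}
1\leq\sum_i\chi_i\leq\kappa,\qquad\sum_i|\nabla\chi_i|\leq\kappa|A|\qquad\text{a.e. in $M$.}
\end{equation}
Only finitely many of the functions $\chi_iu$ do not vanish identically, since $\gamma$ is bounded on the support of $u$.

We claim that each function $w=\chi_iu$ satisfies
\begin{equation}\label{frozen}
\|w\|_{L^{n'}(M)}\leq c(n)\int_M|\nabla w|\,dV .
\end{equation}
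Choose $P\in GL_n(\R)$ such that $N_i(P^{T}\xi)=|\xi|$ for $\xi\in\R^n$, and consider the local diffeomorphism $\Pi=PU:M\to\R^n$. Since $\xi\cdot\Pi=(P^T\xi)\cdot U$, we have
$$
e^{-2}|\xi|\leq|\nabla(\xi\cdot\Pi)|\leq e^2|\xi|\qquad\text{in $\{w>0\}$, for $\xi\in\R^n$.}
$$
In other words, the singular values of $d\Pi$ belong to $[e^{-2},e^2]$ in the set $\{w>0\}$. The map $\Pi$ need not be injective, and we define
$$
W(y)=\sum_{x\in\Pi^{-1}(y)}w(x)\qquad\text{for $y\in\R^n$.}
$$
Cover the support of $w$ by finitely many open sets on which $\Pi$ is a diffeomorphism, and take a subordinate partition of unity. This shows that $W\in\Lip(\R^n)$ and that $dW_y=\sum_{x\in\Pi^{-1}(y)}dw_x\circ(d\Pi_x)^{-1}$ for a.e. $y$. Since $\nabla w=0$ a.e. in $\{w=0\}$, and $W(y)^{n'}\geq\sum_{x\in\Pi^{-1}(y)}w(x)^{n'}$, the area formula gives
$$
\int_Mw^{n'}\,dV\leq e^{2n}\int_{\R^n}W^{n'}\,dy,\qquad\int_{\R^n}|DW|\,dy\leq e^{2n+2}\int_M|\nabla w|\,dV .
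$$
Thus \eqref{frozen} follows from the Euclidean Sobolev inequality for $W$.

By \eqref{chi} and \eqref{frozen},
\begin{align*}
\|u\|_{L^{n'}(M)}\leq\sum_i\|\chi_iu\|_{L^{n'}(M)}&\leq c(n)\sum_i\int_M\big(\chi_i|\nabla u|+u|\nabla\chi_i|\big)\,dV\\
&\leq c(n)\,\kappa\int_M\big(|\nabla u|+|A|u\big)\,dV .\qedhere
\end{align*}
\end{proof}

Theorem \ref{thm:hardy} now allows us to trade $A$ for $H$. The result is a Faber--Krahn inequality for the operator $-\Delta+|H|^2$.

\begin{lemma}\label{lem:FK}
There exists a constant $c=c(n)$ such that
\begin{equation}\label{FK}
\int_Mu^2\,dV\leq c\,V(u)^{\frac2n}\int_M\big(|\nabla u|^2+|H|^2u^2\big)\,dV
\end{equation}
for every spacelike submanifold $M$ of $\R^{n,m}$ and every $u\in\Lip(M)$.
\end{lemma}

\begin{proof}
By H\"older's inequality and \eqref{L1}, applied to $u^2$,
$$
\|u\|_{L^2(M)}^2\leq V(u)^{\frac1n}\|u^2\|_{L^{n'}(M)}\leq c\,V(u)^{\frac1n}\|u\|_{L^2(M)}\big(2\|\nabla u\|_{L^2(M)}+\|Au\|_{L^2(M)}\big).
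$$
It remains to use \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We may assume that $u\geq0$ and $u\not\equiv0$. Set $\mu_j=2^{-j}V(u)$ for $j\geq-1$, and
$$
t_j=\inf\{t\geq0:\,|\{u>t\}|\leq\mu_j\}\qquad\text{for $j\geq0$.}
$$
The sequence $\{t_j\}$ is non-decreasing, $t_0=0$, and $t_j\to\max u$. Furthermore,
\begin{equation}\label{levels}
|\{u>t_j\}|\leq\mu_j,\qquad\text{and}\qquad|\{u\geq t_j\}|\geq\mu_j\quad\text{if $t_j>0$.}
\end{equation}
For $j\geq0$, let
$$
d_j=t_{j+1}-t_j,\qquad u_j=\min\{(u-t_j)_+,d_j\}.
$$
Then $\sum_ju_j=u$. Almost everywhere, $\nabla u_j$ equals $\nabla u$ in $\{t_j<u<t_{j+1}\}$ and vanishes outside this set. By \eqref{levels}, $V(u_j)\leq\mu_j$ and $\int_Mu_j^2\,dV\geq\frac12d_j^2\mu_j$. Inequality \eqref{FK} for $u_j$ thus provides a constant $c_0=c_0(n)>0$ such that
\begin{equation}\label{dj}
\big(c_0\,d_j\,\mu_j^{-\frac1n}\big)^2\leq\frac1{\mu_j}\int_{\{u>t_j\}}\frac{|\nabla u_j|^2+|H|^2u_j^2}2\,dV .
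\end{equation}
The function $t\mapsto\Phi(\sqrt t)$ is convex, non-decreasing and vanishes at $0$, and $|\{u>t_j\}|\leq\mu_j$. Hence Jensen's inequality can be applied to \eqref{dj}, and yields
$$
\mu_j\,\Phi\big(c_0\,d_j\,\mu_j^{-\frac1n}\big)\leq\frac12\int_M\big(\Phi(|\nabla u_j|)+\Phi(|H|u_j)\big)\,dV .
$$
The function $\Phi$ is itself convex and vanishes at $0$, so that $\sum_j\Phi(|H|u_j)\leq\Phi(|H|u)$. Summing over $j$, we obtain
\begin{equation}\label{sum}
\sum_{j\geq0}\mu_j\,\Phi\big(c_0\,d_j\,\mu_j^{-\frac1n}\big)\leq\frac12\int_M\big(\Phi(|\nabla u|)+\Phi(|H|u)\big)\,dV .
\end{equation}

Let $r_j=(\mu_j/\omega_n)^{1/n}$ for $j\geq-1$. Define $v$ as the radial function that equals $t_{j+1}$ on $\{|y|=r_j\}$ for $j\geq-1$, is affine in $|y|$ between consecutive spheres, vanishes for $|y|\geq r_{-1}$, and equals $\max u$ at the origin. For $j\geq0$, the annulus $\{r_j<|y|<r_{j-1}\}$ has volume $\mu_j$, and in it
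$$
|Dv|=\frac{\omega_n^{1/n}}{2^{1/n}-1}\,d_j\,\mu_j^{-\frac1n}.
$$
These numbers are bounded uniformly in $j$, by \eqref{dj}. Thus $v$ is Lipschitz, and \eqref{sum} is inequality \eqref{comp2}. Finally, if $0\leq t<\max u$, choose $j$ such that $t_j\leq t<t_{j+1}$. Then
$$
|\{u>t\}|\leq\mu_j=|\{|y|\leq r_j\}|\leq|\{v>t\}|,
$$
which proves \eqref{comp1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $p\geq2$, the function $\Phi(t)=t^p$ is admissible in Theorem \ref{thm:comp}. The function $v$ from that theorem therefore satisfies $\|Dv\|_{L^p(\R^n)}\leq c(n)\,\E_p(u)$. By \eqref{comp1}, the left-hand sides of \eqref{main1}--\eqref{main3} do not decrease if $|u|$ and $M$ are replaced with $v$ and $\R^n$, the number $\E_n(u)$ in \eqref{main2} being kept fixed. The conclusions now follow from the inequalities of Sobolev, Trudinger \cite{Tr} and Morrey for functions vanishing outside a ball of volume $2V(u)$.
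\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
We use a well-known iteration, see \cite{Car}. For $0<r\leq R$, set $\vartheta(r)=r^{-n}|B(x,r)|$. Apply \eqref{FK} to the function $u=\min\{1,(2-\frac2r\operatorname{dist}(x,\cdot))_+\}$, and estimate the term containing $H$ by H\"older's inequality. This gives
$$
\vartheta(r/2)\leq c_1\,\vartheta(r)\Big(\vartheta(r)^{\frac2n}+\|H\|^2_{L^n(B(x,R))}\Big)
$$
with $c_1=c_1(n)$. Choose $\varepsilon$ such that $4c_1\varepsilon^2=1$. If $\vartheta(R)<\varepsilon^n$, then $\vartheta(2^{-k}R)\leq2^{-k}\vartheta(R)$ for every $k$, by induction. This is impossible, because $\vartheta(r)\to\omega_n$ as $r\to0$.

As for the last assertion, $M$ is not compact, by Lemma \ref{null} (i). If it is complete, there is a point $x_R$ at distance $R/2$ from $x$. The ball $B(x_R,R/4)$ is contained in $B(x,R)\setminus B(x,R/4)$, and the first assertion applies to it when $R$ is large.
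\end{proof}

\section{Construction of the counterexamples}\label{sec:counter}

In this section $m=1$, $1\leq p<n$ and $p^*=\frac{np}{n-p}$. For $\sigma\in(0,1)$, let $\eta_\sigma:[0,\infty)\to[0,1]$ be the continuous function that vanishes on $[0,\sigma^2]$, equals $1$ on $[\sigma,\infty)$, and is affine in $\log t$ in between. If $b>0$ and $b\geq p-1$, then
\begin{equation}\label{cutoff}
\int_0^\infty|\eta_\sigma'(t)|^p\,t^b\,dt\leq\sigma^{b-p+1}|\log\sigma|^{1-p}\to0\qquad\text{as $\sigma\to0$.}
\end{equation}

Part (ii) of Proposition \ref{nec} depends on the next lemma. It says that the mean curvature of any hypersurface can be concentrated into finitely many conical singularities, which have zero $p$-capacity if $p\leq2-\frac1n$. The singularities are modelled on the rotationally symmetric maximal hypersurfaces used as barriers in \cite{BS}.

\begin{lemma}\label{lem:punct}
Assume that $1\leq p\leq2-\frac1n$. Let $M$ be a spacelike submanifold of $\R^{n,1}$, let $u\in C_c^\infty(M)$, and let $\varepsilon>0$. Then there exist a spacelike submanifold $\widetilde M$ of $\R^{n,1}$, with mean curvature $\widetilde H$, and a function $\widetilde u\in\Lip(\widetilde M)$ such that
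\begin{equation}\label{three}
\begin{gathered}
\int_{\widetilde M}|\widetilde u|^{p^*}dV\geq\int_M|u|^{p^*}dV-\varepsilon,\qquad\int_{\widetilde M}|\nabla\widetilde u|^p\,dV\leq\int_M|\nabla u|^p\,dV+\varepsilon,\\
\int_{\widetilde M}|\widetilde H\widetilde u|^p\,dV\leq\varepsilon .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a local modification.} Fix $x\in M$ and $\kappa>0$. After an isometry of $\R^{n,1}$, a neighborhood of $x$ is the graph of a function $g=g(y)$, with $x$ corresponding to $y=0$, and with $g(0)=0$ and $Dg(0)=0$. Set $\rho=|y|$, and let $K(x,\delta)\subset M$ be the set corresponding to $\{\rho\leq\delta\}$. We claim that, for every sufficiently small $\delta$, the functions $g$ and $u$ can be modified in a compact subset of $\{\rho<\delta\}$, possibly after deleting the point $x$, so that the three inequalities \eqref{three} hold for the integrals over $\{\rho\leq\delta\}$, with $\varepsilon$ replaced with $\kappa\delta^n$.

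Let $h=\tr D^2g(0)=\mathcal M(g)(0)$. If $h=0$, no modification is needed, by the continuity of $H$. Assume that $h\neq0$. Given $\theta\in(0,\frac14)$, choose $\beta\in C_c^\infty((2\theta,1))$ with $0\leq\beta\leq1$ and $\beta=1$ on $[3\theta,1-\theta]$. For $0<\rho\leq\delta$, define $q$ and $\psi$ by
$$
q(\rho)=h\,\delta^n\rho^{1-n}\int_{\rho/\delta}^1s^{n-1}\beta(s)\,ds,\qquad\psi'=\frac q{\sqrt{1+q^2}},\qquad\psi(\delta)=0 .
$$
Regarded as a radial function of $y$, the function $\psi$ vanishes near $\{\rho=\delta\}$, satisfies $|D\psi|<1$, and
\begin{equation}\label{Mpsi}
\mathcal M(\psi)=\rho^{1-n}\big(\rho^{n-1}q\big)'=-h\,\beta(\rho/\delta).
\end{equation}
Fix a smooth function $\zeta_0:[0,\infty)\to[0,1]$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$, and set
$$
\zeta(y)=\zeta_0\Big(\frac\rho{\theta\delta}\Big),\qquad\widetilde g=\zeta g+\psi,\qquad\overline u=u(0)+\zeta\,(u-u(0)).
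$$
Below, $C$ denotes constants independent of $\theta$ and $\delta$, and $C_\theta$ constants independent of $\delta$. The symbol $o(1)$ denotes quantities tending to $0$, uniformly in $y$, as $\delta\to0$ with $\theta$ fixed.

In $\{0<\rho\leq\theta\delta\}$, the graph of $\widetilde g=\psi$ is spacelike and maximal, and $\overline u$ is constant. Since $|g|\leq C\rho^2$ and $|Dg|+|u-u(0)|\leq C\rho$, in the annulus $\{\theta\delta\leq\rho\leq\delta\}$ we have
$$
|D(\zeta g)|\leq C\delta,\qquad|D^2(\zeta g)|+|D\overline u|\leq C,\qquad|D\psi|\leq C_\theta\,\delta,\qquad|D^2\psi|\leq C_\theta .
$$
Hence, over this annulus, the metrics of the graphs of $g$ and $\widetilde g$ differ from the Euclidean metric by $o(1)$. In particular, the graph of $\widetilde g$ is spacelike for small $\delta$. Moreover, $\mathcal M(f)=\tr D^2f+O(|Df|^2|D^2f|)$ whenever $|Df|\leq\frac12$. Applying this to $f=\widetilde g$ and to $f=\psi$, and using \eqref{Mpsi}, we get
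$$
\mathcal M(\widetilde g)=\tr D^2(\zeta g)-h\,\beta(\rho/\delta)+o(1)
$$
in the annulus. Thus $|\mathcal M(\widetilde g)|\leq C+o(1)$ there, and $\mathcal M(\widetilde g)=o(1)$ in $E=\{3\theta\delta\leq\rho\leq(1-\theta)\delta\}$. The complement of $E$ in $\{\rho\leq\delta\}$ has Lebesgue measure at most $C\theta\delta^n$, and $\overline u=u$ in $E$. By \eqref{graph}, the pair $\widetilde g$, $\overline u$ satisfies the three inequalities of the claim with errors at most $(C\theta+o(1))\delta^n$. The first one holds even if $|\overline u|^{p^*}$ is integrated over $E$ only. Choosing first $\theta$ and then $\delta$ small, we make these errors less than $\frac\kappa2\delta^n$.

It remains to make the function vanish near the deleted point. Let $\widetilde u=\eta_\sigma(\rho)\,\overline u$, with $\sigma<\theta\delta$. This leaves the integral over $E$ and the integral containing the mean curvature unchanged. By \eqref{graph}, the integral of the $p$-th power of the gradient increases by
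$$
|u(0)|^p\int_{\{\rho<\sigma\}}|\eta_\sigma'(\rho)|^p\,(1+q^2)^{\frac{p-1}2}\,dy\leq C'\int_0^\infty|\eta_\sigma'(\rho)|^p\,\rho^{(n-1)(2-p)}\,d\rho,
$$
where $C'$ is independent of $\sigma$. The assumption $p\leq2-\frac1n$ is equivalent to $(n-1)(2-p)\geq p-1$. By \eqref{cutoff}, the last integral tends to $0$ with $\sigma$, and the claim follows.

\emph{Step 2: covering.} Let $O$ be an open neighborhood of the support of $u$, with compact closure in $M$. For $x$ in the support of $u$ and $\delta$ sufficiently small, Step 1 applies to $K(x,\delta)$, and this compact set has the following further properties: it is contained in $O$, it lies between the closed geodesic balls with center $x$ and radii $\delta/2$ and $\delta$, and its volume is at least $\frac12\omega_n\delta^n$. By Vitali's covering theorem, finitely many pairwise disjoint sets of this kind cover the support of $u$, up to a set of volume at most $\kappa$. Perform the modification of Step 1 in each of them. We obtain a smooth spacelike immersion of the complement $\widetilde M$ of a finite subset of $M$, and a function $\widetilde u\in\Lip(\widetilde M)$. They satisfy \eqref{three} with errors at most
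$$
\kappa\Big(\frac{2|O|}{\omega_n}+\max_M|Hu|^p\Big).
$$
Since $\kappa$ is arbitrary, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nec}]
(i) Consider the function $u(y)=\min\{1,(2-\max_i|y_i|)_+\}$ on $\R^n$. Up to a null set, $Du\neq0$ only in the disjoint open sets
$$
P_i=\big\{y:\,1<|y_i|<2,\ |y_j|<|y_i|\text{ for }j\neq i\big\},\qquad i=1,\dots,n,
$$
and $u=2-|y_i|$ in $P_i$. Given $\delta\in(0,1)$, choose $\chi_i\in C_c^\infty(P_i)$ with $0\leq\chi_i\leq1$ and such that $P_i\setminus\{\chi_i=1\}$ has Lebesgue measure at most $\delta$. Choose also a smooth $1$-periodic function $Z$ with $|Z'|\leq1-\delta$, equality holding outside a subset of $[0,1]$ of measure at most $\delta$. For $k\in\mathbb N$, set
$$
g(y)=\frac1k\sum_{i=1}^n\chi_i(y)\,Z(ky_{i+1}),\qquad\text{where $y_{n+1}=y_1$.}
$$
As $k\to\infty$, we have $|Dg|\leq1-\delta+O(1/k)$ and $Du\cdot Dg=O(1/k)$. By \eqref{graph}, for large $k$ the graph of $g$ is spacelike and $|\nabla u|\leq2$ on it. The density $\sqrt{1-|Dg|^2}$ never exceeds $1$, and it is at most $\sqrt{2\delta}$ where $\chi_i=1$ and $|Z'(ky_{i+1})|=1-\delta$. Hence $\int|\nabla u|^p\,dV\leq c(n,p)\sqrt\delta$ for large $k$. On the other hand, $u=1$ and $g=0$ in $[-1,1]^n$, so that $\int|u|^{p^*}dV\geq2^n$. As $\delta$ is arbitrary, (i) follows.

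(ii) Suppose that \eqref{main1} holds with the same constant $c$ on all spacelike submanifolds of $\R^{n,1}$. Apply it to $\widetilde M$ and $\widetilde u$ from Lemma \ref{lem:punct}, and let $\varepsilon\to0$. We deduce \eqref{noH} for every $M$ and every $u\in C_c^\infty(M)$, and then, by approximation, for every $u\in\Lip(M)$. This contradicts (i).

(iii) We use the product of $\R^{n-2}$ with one of the maximal surfaces of revolution in $\R^{2,1}$ described in \cite{Ko}. Let $f(s)=\sqrt{1-s^2}$, and immerse $M=(-1,1)\times\R\times\R^{n-2}$ by
$$
X(s,\tau,z)=\big(\arcsin s,\ f(s)\sinh\tau,\ z,\ f(s)\cosh\tau\big).
$$
The induced metric is $ds^2+f^2d\tau^2+|dz|^2$. Therefore $dV=f\,ds\,d\tau\,dz$ and
$$
\Delta=f^{-1}\partial_s(f\,\partial_s)+f^{-2}\partial_\tau^2+\Delta_z .
$$
Since $f\,(\arcsin s)'=1$ and $(ff')'=-1$, we have $H=\Delta X=0$. Fix $\chi\in C_c^\infty(\R^{n-1})\setminus\{0\}$, and let
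$$
u(s,\tau,z)=\eta_\sigma(1-|s|)\,\chi\Big(\frac\tau R,\frac zR\Big).
$$
As $f\leq1$, we have $|\nabla u|\leq|\eta_\sigma'||\chi|+(Rf)^{-1}|D\chi|$. If $p\leq\frac32$, then \eqref{cutoff} applies with $b=\frac12$, and $f^{1-p}$ is integrable on $(-1,1)$. Hence
$$
\limsup_{\sigma\to0}\|\nabla u\|^p_{L^p(M)}\leq c_1R^{n-1-p},\qquad\lim_{\sigma\to0}\|u\|^p_{L^{p^*}(M)}=c_2R^{n-1-p+\frac pn},
$$
with positive constants $c_1$ and $c_2$ independent of $R$. Letting $R\to\infty$ shows that \eqref{main1} fails on $M$ for every constant $c$.
\end{proof}

\end{document}
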